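\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{ex}[dfn]{Example}
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bs{\mathbf{s}}
\newcommand\cS{\mathcal{S}}
\newcommand\cP{\mathcal{P}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\DeclareMathOperator{\asdim}{asdim}

\begin{document}

\title[Asymptotic dimension of cluster modular groups]
{On the asymptotic dimension and the Novikov conjecture for cluster modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cluster modular group of any skew-symmetrizable seed with $n$ mutable vertices has asymptotic dimension at most $2n-2$. The order of growth in $n$ is optimal. It follows that all cluster modular groups are exact and satisfy the Novikov conjecture. The proof rests on a dimension estimate for packings of ellipsoids of arbitrary shapes.
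\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The sequences of mutations and relabellings which bring an exchange matrix back to itself form a group, once we identify sequences that induce the same birational maps. This is the \emph{cluster modular group} of Fock and Goncharov \cite{FG09}. Up to finite index it is the group of cluster automorphisms studied in \cite{ASS12}. Mapping class groups of punctured surfaces arise in this way \cite{FST08}. Other cluster modular groups receive homomorphisms from braid groups \cite{Fra20} or from Weyl groups \cite{GS18}. For a general exchange matrix, the definition provides neither generators nor a cocompact model for the group.

Much is known about the large scale geometry of the examples coming from surfaces. Hamenst\"adt \cite{Ham09} and Kida \cite{Kid08} proved that mapping class groups are exact, and therefore satisfy the Novikov conjecture. Bestvina, Bromberg and Fujiwara \cite{BBF15} proved the stronger statement that the following invariant, introduced by Gromov \cite{Gro93}, is finite for these groups.

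\begin{dfn}[asymptotic dimension: Definition \ref{dfn:asdim}]
A metric space $Y$ satisfies $\asdim Y\le k$ if for every $r>0$ its points can be coloured with $k+1$ colours so that the monochromatic chains with steps of length at most $r$ have uniformly bounded diameters. A countable group is given any left-invariant metric whose balls are finite.
\end{dfn}

Behrstock, Hagen and Sisto \cite{BHS17}, using \cite{BB19}, obtained a bound which is quadratic in the complexity of the surface. These works depend on curve complexes, subsurface projections or train tracks. We consider the problem of whether finiteness of the asymptotic dimension, exactness and the Novikov conjecture hold for \emph{every} cluster modular group. To our knowledge none of the three was known in this generality. Our main theorem settles the problem, with a linear bound.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:Novikov}]\label{thm:intro}
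Let $\Gamma$ be the cluster modular group of a skew-symmetrizable seed with $n\ge1$ mutable vertices. Then
\[
\asdim\Gamma\le 2n-2 .
\]
In particular, every subgroup of $\Gamma$ is exact, embeds coarsely into a Hilbert space, and satisfies the Novikov conjecture.
\end{thm}

There is no hypothesis on the mutation class, and $\Gamma$ is not assumed to be finitely generated. No bound valid for all seeds can be smaller than $2n/3-5$ (Proposition \ref{prop:lower}). We do not determine the best coefficient of $n$.

The input from cluster theory is the fan of $g$-vector cones, conjectured in \cite{FG09} and established by Gross, Hacking, Keel and Kontsevich \cite{GHKK18}. It realizes the cluster complex inside the tropical $\mathcal X$-space. The cones in one $\Gamma$-orbit may become arbitrarily thin. However, two cones attached to nearby elements of $\Gamma$ differ by a bounded linear map \emph{in the frame of either cone}. This leads us to measure the distance between two ellipsoids $E,E'\subset\R^d$ by
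\[
\rho(E,E'):=\log\min\{\lambda\ge1\mid E\subset\lambda E',\ E'\subset\lambda E\},
\]
where $\lambda E$ is the dilate of $E$ about its own centre. Theorem \ref{thm:intro} is deduced from the next result.

\begin{thm}[packings of ellipsoids: Theorem \ref{thm:packing}]\label{thm:intro-packing}
Every set of pairwise disjoint open ellipsoids in $\R^d$ has asymptotic dimension at most $2d$ with respect to $\rho$.
\end{thm}

The closest earlier results that we know concern intersection graphs of convex sets of bounded aspect ratio; see Dvo\v r\'ak--Norin \cite{DN} and Liu--Norin \cite{LN26}. We have to allow unbounded aspect ratios, and instead we compare the shapes of neighbouring sets. The general permanence properties used in the proof are due to Bell--Dranishnikov \cite{BD01,BD06}, Brodskiy--Dydak--Levin--Mitra \cite{BDLM08} and Benjamini--Schramm--Tim\'ar \cite{BST12}.

Section \ref{sec:def} fixes the definitions and states the known results which we need. Both theorems are proved in Section \ref{sec:main}, where we also treat exchange graphs with bounded exchange matrices. In Section \ref{sec:ex} we specialize to surfaces and obtain the lower bound. Appendix \ref{app} contains proofs of the permanence properties in the uniform form required by our induction.

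\section{Cluster modular groups and asymptotic dimension}\label{sec:def}

\subsection{Seeds and the cluster modular group}

Fix $n\ge1$ and two fields $\mathcal F_A$, $\mathcal F_X$ of rational functions in $n$ variables over $\mathbb Q$. We write $[a]_+:=\max(a,0)$.

\begin{dfn}[seeds and moves]
A \emph{seed} of rank $n$ is a triple $\bs=(B,(A_i),(X_i))$. Here $B=(b_{ij})$ is a skew-symmetrizable integer $n\times n$ matrix, called the \emph{exchange matrix}, and $(A_i)_{i=1}^n$, $(X_i)_{i=1}^n$ freely generate $\mathcal F_A$, $\mathcal F_X$ respectively. The \emph{mutation} $\mu_k(\bs)$ is the seed given by
\begin{align*}
b'_{ij}&=\begin{cases}-b_{ij}&\text{if }k\in\{i,j\},\\
b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+&\text{otherwise},\end{cases}\\
A'_k&=A_k^{-1}\Big(\prod_iA_i^{[b_{ik}]_+}+\prod_iA_i^{[-b_{ik}]_+}\Big),\qquad A'_j=A_j\quad(j\ne k),\\
X'_k&=X_k^{-1},\qquad X'_j=X_jX_k^{[b_{kj}]_+}(1+X_k)^{-b_{kj}}\quad(j\neq k).
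\end{align*}
A \emph{move} is a mutation or a permutation of the indices $1,\dots,n$.
\end{dfn}

Fix a seed $\bs_0$, and let $\cS$ be the set of seeds reached from $\bs_0$ by finitely many moves. The \emph{exchange graph} has as vertices the elements of $\cS$ up to permutation of the indices, and as edges the mutations.

A pair $\phi\in\mathrm{Aut}(\mathcal F_A)\times\mathrm{Aut}(\mathcal F_X)$ acts on seeds by transforming the variables and keeping the matrix. This action commutes with all moves. Hence $\phi(\bs_0)\in\cS$ implies $\phi(\cS)=\cS$.

\begin{dfn}[the cluster modular group]
The \emph{cluster modular group} $\Gamma$ of $\bs_0$ is the group of all pairs $\phi$ with $\phi(\cS)=\cS$.
\end{dfn}

The map $\phi\mapsto\phi(\bs_0)$ is a bijection from $\Gamma$ to the set of seeds in $\cS$ having the same exchange matrix as $\bs_0$. Thus $\Gamma$ is countable, and it is the group described in the introduction.

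\subsection{The fan of $g$-vector cones}

Each sequence of moves starting at $\bs_0$ has a \emph{$G$-matrix}, whose columns are the $g$-vectors \cite{FZ07} of the resulting cluster. The following theorem collects what we use about these matrices.

\begin{thm}[\cite{NZ12,GHKK18,Nak21}]\label{thm:fan}\ {}
\begin{enumerate}
\item Two sequences of moves starting at $\bs_0$ have the same $G$-matrix if and only if they end at the same seed. We denote by $G_\bs$ the matrix attached to $\bs\in\cS$.
\item We have $G_{\bs_0}=I$. A permutation of indices permutes the columns $g_1,\dots,g_n$ of $G_\bs$. The mutation $\mu_k$ changes only $g_k$, and replaces it by
\begin{equation}\label{eq:g}
g'_k=-g_k+\sum_{i}[-\varepsilon b_{ik}]_+\,g_i .
\end{equation}
Here $(b_{ij})$ is the exchange matrix of $\bs$, and $\varepsilon\in\{\pm1\}$ depends on $\bs$ and $k$. In particular $G_\bs\in GL_n(\Z)$.
\item The cones $G_\bs(\R^n_{\ge0})$, $\bs\in\cS$, are the maximal cones of a simplicial fan in $\R^n$.
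\end{enumerate}
\end{thm}

Part (1) is the synchronicity theorem \cite[Section 5]{Nak21}. Part (2) is \cite[Proposition 1.3]{NZ12}, combined with the sign-coherence of $c$-vectors proved in \cite{GHKK18}. For part (3) see \cite[Theorem 2.13 and Section 5]{GHKK18}. All three hold for arbitrary skew-symmetrizable matrices.

For $G\in GL_n(\Z)$ put $C(G):=G(\R^n_{>0})$. The columns of $G$ are the primitive vectors on the extremal rays of the closure of $C(G)$. Hence we get the following.

\begin{cor}\label{cor:disjoint}
Any two of the open cones $C(G_\bs)$, $\bs\in\cS$, are equal or disjoint. Each of them is attached to at most $n!$ seeds.
\end{cor}

\begin{rem}[frozen vertices]\label{rem:frozen}
Suppose that a seed has frozen vertices besides its $n$ mutable ones. By \cite[Section 5]{Nak21}, whether a sequence of moves at the mutable vertices is trivial does not depend on the coefficients. So forgetting the frozen vertices embeds its cluster modular group into that of a seed of rank $n$ in our sense. Allowing permutations of the frozen vertices, or the reversal of the exchange matrix as in \cite{ASS12}, enlarges the group by a finite index. Neither passing to a subgroup nor passing to a finite index overgroup increases the asymptotic dimension. We may therefore ignore frozen vertices.
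\end{rem}

\subsection{Asymptotic dimension of families}

An \emph{$r$-chain} in a metric space is a finite sequence of points in which consecutive points are at distance at most $r$. Given a colouring of the space, an \emph{$r$-cell} is an equivalence class for the relation of being joined by a monochromatic $r$-chain.

\begin{dfn}[asymptotic dimension]\label{dfn:asdim}
Let $\cY$ be a family of metric spaces. We write $\asdim\cY\le k$ if for every $r>0$ there is $D$ such that each $Y\in\cY$ has a colouring with $k+1$ colours whose $r$-cells have diameter at most $D$. A single space is regarded as a family with one member.
\end{dfn}

This condition passes to the family of all subspaces of members of $\cY$. A countable group carries left-invariant metrics with finite balls, and they all have the same asymptotic dimension \cite{DS06}.

A family of maps between metric spaces is \emph{controlled} if there is a single function $\omega\colon\R_{>0}\to\R_{>0}$ such that each of the maps sends points at distance at most $r$ to points at distance at most $\omega(r)$. A family of spaces has \emph{bounded geometry} if for every $r$ there is a common finite bound for the cardinalities of all the balls of radius $r$ in its members.

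\begin{lem}[permanence properties]\label{lem:perm}
Let $\cY$ and $\cZ$ be families of metric spaces.
\begin{enumerate}
\item Suppose that $\cZ$ has bounded geometry and $\asdim\cZ\le k$. If there is a controlled family of injections from the members of $\cY$ into members of $\cZ$, then $\asdim\cY\le k$.
\item Suppose that $\asdim\cZ\le k$. If, for a fixed $m$, each member of $\cY$ is a union of at most $m$ subspaces belonging to $\cZ$, then $\asdim\cY\le k$.
\item Let $(h_Y\colon Y\to\R)_{Y\in\cY}$ be a controlled family. Suppose that for each $L>0$ we have
\[
\asdim\{h_Y^{-1}([a,a+L])\mid Y\in\cY,\ a\in\R\}\le k .
\]
Then $\asdim\cY\le k+1$.
\end{enumerate}
\end{lem}

These are versions of the monotonicity under regular maps \cite{BST12}, the finite union theorem \cite{BD01}, and the Hurewicz-type theorem \cite{BD06,BDLM08}. See Appendix \ref{app} for proofs. Note that (1) asks for no lower bound on the distances between images.

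\section{Asymptotic dimension of cluster modular groups}\label{sec:main}

The aim of this section is the following theorem.

\begin{thm}\label{thm:main}
Let $\bs_0$ be a seed of rank $n$.
\begin{enumerate}
\item The cluster modular group $\Gamma$ of $\bs_0$ satisfies $\asdim\Gamma\le2n-2$.
\item Let $Y$ be a connected subgraph of the exchange graph, with its own path metric on the vertices. If the entries of the exchange matrices at the vertices of $Y$ are bounded, then $\asdim Y\le 2n-2$.
\end{enumerate}
\end{thm}

We first study ellipsoids, then pass to simplicial cones, and return to seeds in the last subsection.

\subsection{Packings of ellipsoids}

An \emph{ellipsoid} in $\R^d$ is the image of the open unit ball $\mathbb B$ under an invertible affine map. For ellipsoids $E,E'$, let $\rho(E,E')$ be the logarithm of the least $\lambda\ge1$ such that $E\subset\lambda E'$ and $E'\subset\lambda E$, where each ellipsoid is dilated about its own centre. This number does not change when the same invertible affine map is applied to $E$ and $E'$.

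\begin{dfn}[packings]
A \emph{packing} in $\R^d$ is a set of pairwise disjoint ellipsoids. Let $\cP_d$ be the family of all packings in $\R^d$, each equipped with $\rho$.
\end{dfn}

\begin{lem}\label{lem:metric}
The function $\rho$ is a metric, and $\cP_d$ has bounded geometry.
\end{lem}

\begin{proof}
For the triangle inequality it is enough to show that $E\subset\lambda E'$ implies $\mu E\subset\mu\lambda E'$ for $\mu\ge1$. We may assume $E'=\mathbb B$. Write $E=c+T\mathbb B$ with $T$ linear. Every point of $T\mathbb B$ is half the difference of two points of $E$, so $T\mathbb B\subset\lambda\mathbb B$. Therefore the dilate $c+\mu T\mathbb B=E+(\mu-1)T\mathbb B$ lies in $\mu\lambda\mathbb B$. The other axioms are clear.

If $\rho(E,E')\le r$, then $E'$ lies in $e^rE$ and has volume at least $e^{-dr}\mathrm{vol}(E)$. Hence a packing contains at most $e^{2dr}$ such ellipsoids $E'$.
\end{proof}

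The next lemma says that sections which are not too close to the boundary remain comparable.

\begin{lem}[sections]\label{lem:slice}
Let $d\geq 2$, and let $H\subset\R^d$ be an affine hyperplane meeting both $\frac12E$ and $\frac12E'$. Then $E\cap H$ and $E'\cap H$ are ellipsoids in $H$, and
\[
\rho(E\cap H,E'\cap H)\le\rho(E,E')+\log2 .
\]
\end{lem}

\begin{proof}
Put $\lambda:=e^{\rho(E,E')}$. By affine invariance we may assume $E=\mathbb B$. Then $H$ is at distance $a<1/2$ from the origin. The sets $E\cap H$ and $\lambda E\cap H$ are concentric balls in $H$, of radii $\sqrt{1-a^2}>1/2$ and $\sqrt{\lambda^2-a^2}\le\lambda$. Thus
\[
E'\cap H\subset\lambda E\cap H\subset2\lambda(E\cap H).
\]
The same holds with $E$ and $E'$ interchanged.
\end{proof}

\begin{thm}\label{thm:packing}
For every $d\ge1$ we have $\asdim\cP_d\le2d$.
\end{thm}

\begin{proof}
We use induction on $d$. For an ellipsoid $E$, write its image under the last coordinate $x_d$ as the interval $(t(E)-s(E),\,t(E)+s(E))$. If $\rho(E,E')\le r$, then
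\begin{equation}\label{eq:control}
|\log s(E)-\log s(E')|\le r,\qquad |t(E)-t(E')|\le e^r s(E).
\end{equation}

\emph{Step 1: ellipsoids cut by one hyperplane.} For $P\in\cP_d$ and $c\in\R$ put
\[
P_c:=\{E\in P\mid |t(E)-c|<s(E)/2\}.
\]
We claim that the family of all the spaces $P_c$ has asymptotic dimension at most $2d-2$. If $d=1$, then $P_c$ consists of disjoint intervals containing $c$, so it has at most one element. Let $d\ge2$ and $H:=\{x_d=c\}\cong\R^{d-1}$. The sections $E\cap H$, $E\in P_c$, are non-empty and pairwise disjoint. Hence $E\mapsto E\cap H$ is an injection of $P_c$ into a member of $\cP_{d-1}$. These injections form a controlled family by Lemma \ref{lem:slice}. The claim follows from the induction hypothesis, Lemma \ref{lem:metric} and Lemma \ref{lem:perm}(1).

\emph{Step 2: ellipsoids of comparable widths.} Fix $K\ge1$. For $P\in\cP_d$ and $\sigma>0$ put
\[
P^\sigma:=\{E\in P\mid\sigma\le s(E)\le K\sigma\}.
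\]
We claim that the family of all the spaces $P^\sigma$ has asymptotic dimension at most $2d-1$. The functions $h:=t/\sigma\colon P^\sigma\to\R$ form a controlled family by \eqref{eq:control}, with $\omega(r)=Ke^r$.

Let $L>0$ and $a\in\R$, and put $c_j:=\sigma(a+j/2)$ for $j=0,1,\dots,\lceil2L\rceil$. If $E\in P^\sigma$ and $h(E)\in[a,a+L]$, then
\[
|t(E)-c_j|\le\sigma/4<s(E)/2
\]
for some $j$. So $h^{-1}([a,a+L])$ is covered by the sets $P_{c_j}$, whose number depends only on $L$. By Step 1 and Lemma \ref{lem:perm}(2), for fixed $L$ these preimages form a family of asymptotic dimension at most $2d-2$. Lemma \ref{lem:perm}(3) now gives the claim.

\emph{Step 3: all ellipsoids.} The functions $\log s\colon P\to\R$, $P\in\cP_d$, form a controlled family by \eqref{eq:control}. The preimage of $[a,a+L]$ is the space $P^\sigma$ of Step 2 with $\sigma=e^a$ and $K=e^L$. A second application of Lemma \ref{lem:perm}(3) gives $\asdim\cP_d\le2d$.
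\end{proof}

\begin{ex}
The balls of radius $1/2$ centred at the points of $\Z^d$ form a packing. Two of them whose centres are at Euclidean distance $\ell$ are at $\rho$-distance $\log(1+2\ell)$. This packing is coarsely equivalent to $\Z^d$, so the bound in Theorem \ref{thm:packing} cannot be lowered below $d$.
\end{ex}

\subsection{Packings of simplicial cones}

A cone in $\R^n$ is a subset of an $(n-1)$-dimensional sphere, but our cones need not fit into a common affine chart. We therefore divide them into finitely many classes, and inscribe an ellipsoid in a suitable part of each cone.

\begin{lem}\label{lem:inscribe}
Let $n\ge2$. There are a partition of $GL_n(\Z)$ into at most $2n^2$ classes, an affine hyperplane $H\subset\R^n$ for each class, and an ellipsoid $E(G)$ in $H$ for each $G$ in that class, with the following properties.
\begin{enumerate}
\item $E(G)\subset C(G)$.
\item For each $M\in GL_n(\Z)$ there is a number $R(M)$ such that $\rho(E(G),E(GM))\le R(M)$ whenever $G$ and $GM$ lie in the same class.
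\end{enumerate}
\end{lem}

\begin{proof}
The vectors $w_m:=e_m+(1,\dots,1)$, $m=1,\dots,n$, form a basis of $\R^n$. Given $G$, choose a pair $(i,j)$ for which the $i$-th coordinate of $Gw_j$ has the largest absolute value, and let $\tau\in\{\pm1\}$ be the sign of this coordinate. The triple $(i,j,\tau)$ is the class of $G$.

Fix a class. Put $\ell(x):=\tau x_i$ and $H:=\{\ell=1\}$. For $G$ in this class define
\[
a_G:=\ell(Gw_j)>0,\qquad f_G:=a_G^{-1}\,\ell\circ G .
\]
By the choice of $(i,j)$, the linear form $f_G$ satisfies
\begin{equation}\label{eq:f}
f_G(w_j)=1,\qquad |f_G(w_m)|\le1\quad(m=1,\dots,n).
\end{equation}
The affine map
\[
u_G\colon\R^{n-1}\to\R^n,\qquad (z_m)_{m\ne j}\mapsto w_j+\sum_{m\ne j}z_m\big(w_m-f_G(w_m)w_j\big)
\]
is a bijection onto the hyperplane $\{f_G=1\}$. Its inverse is the restriction of the linear map $\pi\colon\sum_mz_mw_m\mapsto(z_m)_{m\ne j}$, which does not depend on $G$. Hence
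\[
\alpha_G:=a_G^{-1}\,G\circ u_G\colon\R^{n-1}\to H
\]
is an affine isomorphism. Let $U\subset\R^{n-1}$ be the open ball of radius $1/(4n)$ about the origin, and set $E(G):=\alpha_G(U)$.

(1) The coordinates of $w_j$ are at least $1$. Those of $w_m-f_G(w_m)w_j$ have absolute value at most $4$. For $z\in U$ we have $\sum|z_m|<1/4$. It follows that
\begin{equation}\label{eq:u}
u_G(U)\subset(0,3)^n,
\end{equation}
and so $E(G)\subset G(\R^n_{>0})$.

(2) Let $G':=GM$ be in the same class. Then $\alpha_{G'}=a_G^{-1}G\circ\big((a_G/a_{G'})M\circ u_{G'}\big)$, and therefore
\[
\alpha_G^{-1}\circ\alpha_{G'}=\frac{a_G}{a_{G'}}\;\pi\circ M\circ u_{G'},
\qquad\text{where}\quad \frac{a_G}{a_{G'}}=f_{G'}(M^{-1}w_j).
\]
By \eqref{eq:f} the last number is bounded in terms of $M$ alone. By \eqref{eq:u} we obtain $\alpha_G^{-1}(E(G'))\subset\lambda U$ for some $\lambda\ge1$ depending only on $M$. This means $E(G')\subset\lambda E(G)$. Exchanging $G$ with $G'$ and $M$ with $M^{-1}$ gives the other inclusion.
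\end{proof}

\begin{prop}\label{prop:cones}
Let $Y$ be a metric space, and let $y\mapsto G_y$ be a map $Y\to GL_n(\Z)$ satisfying the following conditions.
\begin{enumerate}
\item[(C1)] Any two of the cones $C(G_y)$ are equal or disjoint, and there is $N$ such that each cone is attached to at most $N$ points of $Y$.
\item[(C2)] For every $r$, the set $\{G_y^{-1}G_{y'}\mid d(y,y')\le r\}$ is finite.
\end{enumerate}
Then $\asdim Y\le2n-2$.
\end{prop}

\begin{proof}
If $n=1$, then $Y$ is finite by (C1). Let $n\ge2$. By (C1) we can divide $Y$ into at most $2n^2N$ subsets so that, on each subset $Y'$, the cones $C(G_y)$ are pairwise disjoint and the matrices $G_y$ lie in one class of Lemma \ref{lem:inscribe}.

By part (1) of that lemma, $y\mapsto E(G_y)$ is an injection of $Y'$ onto a packing in $H\cong\R^{n-1}$. By part (2) and (C2), this injection is controlled. Theorem \ref{thm:packing}, Lemma \ref{lem:metric} and Lemma \ref{lem:perm}(1) give $\asdim Y'\le2(n-1)$. We conclude by Lemma \ref{lem:perm}(2).
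\end{proof}

\subsection{Proof of the main theorem and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:fan}(2), a move multiplies $G_\bs$ on the right by an integer matrix. For a permutation of indices this is the corresponding permutation matrix. For the mutation $\mu_k$ it is one of two matrices determined by $k$ and the exchange matrix of $\bs$.

(1) Equip $\Gamma$ with a left-invariant metric with finite balls, and put $G_\phi:=G_{\phi(\bs_0)}$. Since $\phi\mapsto\phi(\bs_0)$ is injective, Corollary \ref{cor:disjoint} gives (C1) with $N=n!$.

Let $\psi\in\Gamma$. Choose a sequence of $m$ moves
\[
\bs_0\to\bs_1\to\dots\to\bs_m=\psi(\bs_0).
\]
For any $\phi\in\Gamma$, the sequence
\[
\phi(\bs_0)\to\phi(\bs_1)\to\dots\to\phi(\bs_m)=\phi\psi(\bs_0)
\]
consists of the same moves and passes through the same exchange matrices. Only the signs $\varepsilon$ in \eqref{eq:g} can depend on $\phi$. Thus $G_\phi^{-1}G_{\phi\psi}$ takes at most $2^m$ values as $\phi$ ranges over $\Gamma$. For given $r$, the inequality $d(\phi,\phi\psi)=d(1,\psi)\le r$ holds for finitely many $\psi$ only. This proves (C2), and Proposition \ref{prop:cones} applies.

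(2) Choose a seed $\bs(y)$ representing each vertex $y$ of $Y$, and put $G_y:=G_{\bs(y)}$. Again (C1) follows from Corollary \ref{cor:disjoint}. Only finitely many exchange matrices occur. Hence $G_y^{-1}G_{y'}$ takes finitely many values as $(y,y')$ ranges over the edges of $Y$. Multiplying along paths gives (C2), and Proposition \ref{prop:cones} applies.
\end{proof}

\begin{rem}
The proof of (1) shows that $\phi\mapsto G_\phi$ is a controlled injection $\Gamma\to GL_n(\Z)$, although it is not a homomorphism in general. Arithmetic groups have finite asymptotic dimension \cite{Ji04}, so Lemma \ref{lem:perm}(1) already implies $\asdim\Gamma<\infty$. That argument cannot give better than a quadratic bound, because $GL_n(\Z)$ contains a free abelian group of rank $\lfloor n^2/4\rfloor$. The linear bound comes from the disjointness of the cones.
\end{rem}

\begin{cor}\label{cor:Novikov}
Let $\Lambda$ be a subgroup of the cluster modular group of a seed of rank $n$.
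\begin{enumerate}
\item The group $\Lambda$ has Yu's property A. It is exact, and it embeds coarsely into a Hilbert space.
\item The Baum--Connes assembly map for $\Lambda$, with coefficients in any separable $\Lambda$-$C^*$-algebra, is injective. In particular $\Lambda$ satisfies the Novikov conjecture on higher signatures.
\item If $\Lambda$ has a finite classifying space, then its cohomological dimension is at most $2n-2$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $\asdim\Lambda\le2n-2$ by Theorem \ref{thm:main}. A discrete space of bounded geometry and finite asymptotic dimension has property A \cite[Lemma 4.3]{HR00}. For countable groups, property A implies exactness \cite{Oza00} and coarse embeddability into a Hilbert space \cite{Yu00}. This proves (1). By \cite{STU02}, the assertions in (2) hold for every countable group which embeds coarsely into a Hilbert space. Finally, the cohomological dimension of a group with a finite classifying space does not exceed its asymptotic dimension \cite{Dr09}.
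\end{proof}

Together with Remark \ref{rem:frozen}, this proves Theorem \ref{thm:intro}.

\begin{rem}
For a seed of finite mutation type, Theorem \ref{thm:main}(2) applies to the whole exchange graph. When the exchange matrices are unbounded, condition (C2) is no longer available, and we make no claim about the whole graph.
\end{rem}

\section{Examples: once-punctured surfaces and a lower bound}\label{sec:ex}

Let $F_g$ be a closed oriented surface of genus $g\ge1$ with one puncture, and let $MC(F_g)$ be its mapping class group. An ideal triangulation of $F_g$ has $n=6g-3$ arcs. Once its arcs are numbered, it determines a skew-symmetric $n\times n$ exchange matrix. By \cite[Theorem 7.11]{FST08}, the cluster variables of the resulting mutation class correspond to ideal arcs, the clusters to ideal triangulations, and the mutations to flips.

Mapping classes commute with flips and preserve exchange matrices. We thus get a homomorphism from $MC(F_g)$ to the cluster modular group $\Gamma_g$ of this mutation class. Its kernel fixes an ideal triangulation and so is finite. Harer \cite{Har86} showed that $MC(F_g)$ has virtual cohomological dimension $4g-3$, and that its torsion-free subgroups of finite index have finite classifying spaces. Such a subgroup embeds into $\Gamma_g$. Hence \cite{Dr09} and Theorem \ref{thm:main} give
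\begin{equation}\label{eq:surface}
4g-3\le\asdim MC(F_g)\le\asdim\Gamma_g\le12g-8 .
\end{equation}
In this special case the general theorem gives a bound linear in $g$, to be compared with the quadratic bound of \cite{BHS17}. It does not reach the value $4g-3$ predicted by the conjecture of Bestvina and Bromberg recorded there.

\begin{prop}\label{prop:lower}
Let $a(n)$ be the largest asymptotic dimension of the cluster modular group of a seed of rank $n$. Then
\[
\tfrac23n-5\le a(n)\le2n-2 .
\]
\end{prop}

\begin{proof}
Only the lower bound remains, and we may assume $n\ge3$. Put $g:=\lfloor(n+3)/6\rfloor$, so that $6g-3\le n$ and $g\ge(n-2)/6$. Extend the exchange matrix of a triangulation of $F_g$ to an $n\times n$ matrix by zero rows and columns. The cluster modular group of the extended matrix contains $\Gamma_g$, acting trivially on the new variables. By \eqref{eq:surface} we get $a(n)\ge4g-3\ge\frac23n-5$.
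\end{proof}

\appendix

\section{Proofs of the permanence properties}\label{app}

The results of this appendix are known; references are given after Lemma \ref{lem:perm}. We include proofs so that the uniformity of the constants can be checked. Say that a partition of a metric space has \emph{$r$-multiplicity at most $m$} if every subset of diameter at most $r$ meets at most $m$ of its parts.

\begin{lem}\label{lem:mult}
We have $\asdim\cY\le k$ if and only if for every $r>0$ there is $D$ such that each $Y\in\cY$ has a partition of $r$-multiplicity at most $k+1$ into sets of diameter at most $D$.
\end{lem}

\begin{proof}
A set of diameter at most $r$ meets at most one $r$-cell of each colour. This proves the ``only if'' part.

Conversely, take a partition of $2(k+1)r$-multiplicity at most $k+1$ into sets of diameter at most $D$. Let $\Pi_j(x)$ be the set of parts meeting the closed ball of radius $jr$ about $x$. The sets $\Pi_0(x)\subset\dots\subset\Pi_{k+1}(x)$ have cardinalities between $1$ and $k+1$. So we can choose $j(x)\le k$ with
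\[
\Pi(x):=\Pi_{j(x)}(x)=\Pi_{j(x)+1}(x).
\]
Colour $x$ by $|\Pi(x)|$. If $d(x,y)\le r$ and $j(x)\le j(y)$, then $\Pi(x)\subset\Pi_{j(y)+1}(y)=\Pi(y)$. Hence $\Pi$ is constant on each $r$-cell. All points of an $r$-cell are then within distance $kr$ of one part, so its diameter is at most $D+2kr$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:perm}]
Fix $r>0$ and $Y\in\cY$. No constant below depends on $Y$.

(1) Colour the target with $k+1$ colours so that its $\omega(r)$-cells have bounded diameter. By bounded geometry they have at most $N$ points, for a constant $N$. Pull the colouring back to $Y$. An $r$-cell of $Y$ is mapped injectively into an $\omega(r)$-cell. So it has at most $N$ points, and diameter at most $Nr$.

(2) By induction it is enough to treat a disjoint union $Y=Y_1\sqcup Y_2$, where $Y_1$ and $Y_2$ range over families of asymptotic dimension at most $k$. Colour $Y_1$ so that its $r$-cells have diameter at most $D$. Using the same $k+1$ colours, colour $Y_2$ so that its $(D+2r)$-cells have diameter at most $D'$. Let $V$ be an $r$-cell of $Y$. If $V\subset Y_1$, its diameter is at most $D$. Otherwise $V\cap Y_2$ lies in one $(D+2r)$-cell of $Y_2$, and each point of $V$ is within $D+r$ of $V\cap Y_2$. So $V$ has diameter at most $D'+2(D+r)$.

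(3) After multiplying all the functions by one constant, we may assume that $h=h_Y$ varies by at most $1/2$ on each set of diameter at most $r$. Put $L:=2(k+2)$ and $\delta(x):=\mathrm{dist}(h(x),L\Z)$. Consider the two partitions of $Y$ given by
\[
W_j:=h^{-1}\big([jL-L/2,\ jL+L/2)\big),\qquad T_j:=h^{-1}\big([jL,\ (j+1)L)\big)\qquad(j\in\Z).
\]
Colour each $W_j$ with the colours $1,\dots,k+1$ so that its $r$-cells have diameter at most $D$. We call these simply \emph{cells}. By Lemma \ref{lem:mult}, each $T_j$ has a partition of $(r+2D)$-multiplicity at most $k+1$ into sets of diameter at most $D'$. We call these \emph{blocks}. For each cell $V$ and each $j$ with $V\cap T_j\ne\emptyset$, choose a point $p(V,j)\in V\cap T_j$.

We give each $x\in Y$ a label. Let $x\in V\cap T_j$, where $V$ is a cell of colour $i$. If $\delta(x)<i$, the label is the cell $V$. If $\delta(x)\ge i$, the label is the block containing $p(V,j)$. The points with a given label form a set of diameter at most $D'+2D$. By Lemma \ref{lem:mult}, it remains to show that a set $Q$ of diameter at most $r$ carries at most $k+2$ labels. Note that all the points of $Q$ with $\delta\ge1$ lie in a single $T_j$.

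Suppose first that $\delta\ge k+1$ on $Q$. Then every label on $Q$ is a block of this $T_j$. The points $p(V,j)$ involved form a set of diameter at most $r+2D$, so there are at most $k+1$ labels.

Suppose next that $\delta<k+1$ at some point of $Q$. Since $L/2=k+2$, the set $Q$ lies in a single $W_{j'}$. So it meets at most one cell of each colour. A cell of colour $i$ contributes at most two labels. It contributes two only if $\delta$ takes on $Q$ both a value less than $i$ and a value at least $i$. As $\delta$ varies by at most $1/2$ on $Q$, this happens for at most one $i$. Hence there are at most $k+2$ labels.
\end{proof}

\end{document}
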